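\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\Sat}{\mathrm{Sat}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Perf}{Perf}
\newcommand{\hExt}{\widehat{\Ext}}

\newtheorem{theorem}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
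\newtheorem{Remark}[theorem]{Remark}

\title{Relative Koszul duality for smooth affine spherical varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Koszul duality relates Borel equivariant sheaves on a flag variety to monodromic representations of the Langlands dual Lie algebra. Finkelberg, Ginzburg and Travkin conjectured a relative version, in which a spherical variety $X$ replaces the flag variety and a quantization of the dual of $T^*X$ replaces the enveloping algebra. We prove this conjecture for every smooth affine spherical variety with connected generic Borel stabilizer, taking for the dual the quantized $S$-dual of Braverman, Finkelberg and Nakajima. We do not assume the relative derived Satake equivalence. As an application we classify the simple monodromic modules over the quantized dual by the Borel orbits on $X$ and compute their characters.
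\end{abstract}

\section{Introduction}

Let $G$ be a connected reductive group over $\C$. Fix a maximal torus and a Borel subgroup $T\subset B$, with Weyl group $W$, and put $\ft=\mathrm{Lie}(T)$. Let $G^\vee$ be the dual group and let $U$ be the enveloping algebra of $\mathfrak g^\vee$. Let $\rho\in\ft$ be half the sum of the positive roots of $G^\vee$.

Call a $U$ module \emph{monodromic} if the Borel subalgebra $\mathfrak b^\vee$ acts locally finitely, with generalized weights in $X_*(T)-\rho$. Up to the usual twist by $\rho$, this means $B^\vee$ monodromic with unipotent monodromy. The nilpotent part of the action of the Cartan subalgebra commutes with $U$. It makes a monodromic module into a $\C[\ft]$ module, on which the augmentation ideal $\fm$ acts locally nilpotently.

We write $\hExt=\prod_k\Ext^k$. The classical Koszul duality rests on the following result.

\begin{theorem}[\cite{So2}; see also \cite{BGS,BY}]
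Let $L$ be the sum of the simple $B$ equivariant perverse sheaves on $G/B$. Then $\hExt_B(L,L)$ is the endomorphism algebra of a pro-projective generator of a regular block of monodromic $U$ modules.
\end{theorem}

Relative Langlands duality \cite{BZSV} attaches to a suitable spherical variety $X$ a Hamiltonian $G^\vee$ variety $M^\vee$. For $X=GL_{2n}/Sp_{2n}$, Shtotland \cite{Sh} matched the Borel orbits on $X$ with the components of a Lagrangian subvariety built from $M^\vee$. He also matched the two resulting representations of $W$, and proved an affine version for the Iwahori Hecke algebra. His first two statements are cases of \cite[Conjectures 1.1.1 and 1.1.2]{FGT}. Other cases are treated in \cite{FGT,KS}. These conjectures are the numerical counterparts of the following one.

\begin{conj}[{\cite[Conjecture 1.1.3]{FGT}}]\label{conj}
A graded version of the $B$ equivariant derived category of $X$ is equivalent to a graded version of the derived category of monodromic modules over a quantization of $M^\vee$. Compact objects correspond to finitely generated modules, and constructible objects correspond to free pro-unipotent ones.
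\end{conj}

It was suggested in \cite{FGT} that this should follow from the local conjecture of \cite{BZSV}, that is, from the relative derived Satake equivalence. The work \cite{BFT} follows this route and assumes the local conjecture for $X$. We prove Conjecture \ref{conj} without that assumption.

Let $X$ be a smooth affine spherical variety whose generic $B$ stabilizer is connected. This is the condition under which $T^*X$ is hyperspherical. Let $A$ be the quantized $S$-dual of $T^*X$, also called the Plancherel algebra \cite{BFN2,Na,BZSV}. We recall it in Subsection \ref{dual}. It is an algebra with an action of $G^\vee$ and a quantum moment map $U\to A$.

Let $\cO$ be the category of finitely generated $A$ modules that are monodromic over $U$. Let $\widehat\cO$ be the category of pro-objects $M=\varprojlim M/\fm^nM$ with all $M/\fm^nM$ in $\cO$.

For a $B$ orbit $Y\subset X$ let $\IC_Y$ be its intersection cohomology sheaf. Put
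$$L=\bigoplus_Y\IC_Y,\qquad E=\Ext^\bullet_B(L,L),\qquad \widehat E=\hExt_B(L,L).$$
Let $D^{gr}_B(X)$ be the bounded homotopy category of semisimple complexes in $D^b_B(X)$. Let $\widehat\cO^{gr}$ and $\cO^{gr}$ be the categories of finitely generated and of finite dimensional graded $E$ modules.

\begin{theorem}\label{main}
Let $X$ be a smooth affine spherical variety with connected generic Borel stabilizer.
\begin{enumerate}
\item The category $\widehat\cO$ is equivalent to the category of finitely generated $\widehat E$ modules, and $\cO$ corresponds to the finite dimensional ones. Thus the simple objects $L_Y$ of $\cO$ are indexed by the $B$ orbits on $X$, and their projective covers satisfy
$$\Hom(P_Y,P_{Y'})\cong\hExt_B(\IC_Y,\IC_{Y'}).$$
\item The category $D^b_B(X)$ is equivalent to the category $\Perf(E)$ of perfect dg modules over $E$ with zero differential. The algebra $E$ has finite global dimension.
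\item The categories $D^{gr}_B(X)$, $\widehat\cO^{gr}$ and $\cO^{gr}$ are graded versions of $D^b_B(X)$, $\widehat\cO$ and $\cO$. There is an equivalence
$$\widehat\kappa:D^{gr}_B(X)\xrightarrow{\sim}D^b(\widehat\cO^{gr}),\qquad \widehat\kappa(\IC_Y)=P_Y.$$
It restricts to an equivalence $\kappa$ between the compact objects and $D^b(\cO^{gr})$.
\end{enumerate}
\end{theorem}

\begin{Remark}
The theorem concerns the $S$-dual, which is defined for every $X$. That its classical limit is the explicit variety $M^\vee$ of \cite[\S4]{BZSV} is part of the local conjecture, and we do not prove it. The local conjecture is known, for example, in the group case, in the mirabolic case and for $GL_{2n}/Sp_{2n}$ \cite{BF,BFGT,CMNO}. We do not treat twisted cotangent bundles.
\end{Remark}

For $X=GL_{2n}/Sp_{2n}$ the category $\cO$ has $(2n-1)!!$ simple objects, which is the number of Lagrangian components found in \cite{Sh}.

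Theorem \ref{main} gives a Kazhdan--Lusztig character formula. For a cocharacter $\nu$, let $L_\nu$ be its centralizer and let $P_\nu$ be the parabolic subgroup on whose Lie algebra $\nu$ has nonnegative weights. Let $X^\nu$ be the fixed locus of $\nu$, and let $X^{\nu+}$ be the set of $x$ for which $\lim_{t\to0}\nu(t)x$ exists. The simple monodromic $U$ modules $L(\nu,\theta)$ are indexed by a dominant cocharacter $\nu$ and a simple perverse sheaf $\theta$ on $P_\nu\backslash G/B$ (see Section \ref{s6}).

\begin{cor}\label{char}
The multiplicity of $L(\nu,\theta)$ in the $U$ module $L_Y$ equals the total multiplicity of the shifts of $\IC_Y$ in the convolution $\C_{X^{\nu+}}*\theta$.
\end{cor}

\subsection{Beyond spherical varieties}

Part 1 of Theorem \ref{main} combines two results, and the first does not need $X$ to be spherical.

Let $X=G\times^HN$, where $H\subset G$ is connected and reductive and $N$ is a representation of $H$. Call a simple perverse sheaf on $B\backslash X$ \emph{induced} if a shift of it is a summand of $\C_{X^{\nu+}}*\theta$ for some $\nu$ and $\theta$ as above. There are finitely many induced sheaves. Let $E^{ind}$ be the Ext algebra of their sum.

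\begin{theorem}\label{general}
Assume that the centralizer in $G$ of a maximal torus of $H$ is a torus. Then part 1 of Theorem \ref{main} holds with $E$ replaced by $E^{ind}$, the simple objects being indexed by the induced sheaves.
\end{theorem}

This applies to all representations of $G$ and to all symmetric spaces $G/H$ with $H$ connected, including those with roots of type $N$.

\begin{theorem}\label{generation}
If $X$ is as in Theorem \ref{main}, then every $\IC_Y$ is induced.
\end{theorem}

\subsection{Methods of proof}

The morphisms between free equivariant $A$ modules are homology groups of varieties lying over the affine Grassmannian. Completing them at a central character amounts to taking the fixed points of a cocharacter that rotates the loop. These fixed points are fibre products of the attracting sets $X^{\nu+}$ with resolutions of Schubert varieties, and their homology computes Ext groups on $B\backslash X$. To compare compositions, we embed both kinds of morphisms into maps of modules built from Soergel bimodules.

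The use of loop rotation is due to Ben-Zvi and Nadler \cite{BN}, and was proposed for this problem in \cite[Remark 1.1.4]{FGT}. For Coulomb branches of representations, a description of modules by attracting subspaces was given by Webster \cite{We}. The algebraic form of the localization follows \cite[Chapter 8]{CG}.

This argument only sees the induced sheaves. In the approach through the local conjecture, it is that conjecture which ensures that nothing is missed. We replace it by Theorem \ref{generation}, a statement about $X$ itself. Its proof combines the Kirwan--Ness stratification of the complement of the open Borel orbit with Knop's action of $W$ on the Borel orbits.

\subsection{Structure of the paper}

Section \ref{s2} collects known results and defines $A$. Theorem \ref{generation} is proved in Section \ref{s3}. Section \ref{s4} describes the Ext groups between induced sheaves, and Section \ref{s5} compares them with the morphisms on the dual side. Section \ref{s6} proves Theorem \ref{general}, part 1 of Theorem \ref{main} and Corollary \ref{char}. Section \ref{s7} proves parts 2 and 3 of Theorem \ref{main}.

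\section{Preliminaries}\label{s2}

This section fixes notation and states the results that we quote.

\subsection{Borel orbits}

Let $X$ be spherical, with open $B$ orbit $X^\circ$. For a $B$ orbit $Y$, let $A_Y\subset T$ be the identity component of the image in $T$ of the stabilizer of a point of $Y$. Some point of $Y$ is fixed by $A_Y$. Put $d(Y)=\dim A_Y$.

Let $s$ be a simple reflection, with minimal parabolic $P_s$. The stabilizer in $P_s$ of a point of $Y$ maps to $PGL_2=\mathrm{Aut}(P_s/B)$. By \cite{Kn2} there are four possibilities for the image:
\begin{itemize}
\item[(G)] it is $PGL_2$, and $P_sY=Y$;
\item[(U)] it is a proper subgroup containing a nontrivial unipotent group, and $P_sY$ consists of two orbits with the same $d$;
\item[(T)] it is a maximal torus, and $P_sY$ consists of an open orbit $Y_o$ and two orbits $Y_\pm$ with $d(Y_\pm)=d(Y_o)+1$;
\item[(N)] it is the normalizer of a maximal torus, and $P_sY$ consists of an open orbit $Y_o$ and an orbit $Y_c$ with $d(Y_c)=d(Y_o)+1$.
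\end{itemize}
In Knop's action of $W$, the reflection $s$ exchanges the two orbits in case (U), exchanges $Y_\pm$ in case (T), and fixes all other orbits. One has $A_{wY}=wA_Y$. The function $d$ is minimal at $X^\circ$, and the orbits where it is minimal form one $W$ orbit \cite{Kn2}.

\begin{lemma}\label{basic}
Let $X$ be smooth, affine and spherical. By Luna's slice theorem, write $X=G\times^HN$ with $H$ reductive. Choose it so that $T_H=(T\cap H)^\circ$ is a maximal torus of $H$.
\begin{enumerate}
\item Let $S\subset T$ be a torus and $Y$ a $B$ orbit. Then $Y^S$ is empty or a single $Z_B(S)$ orbit. Hence every component of $X^S$ is a smooth affine spherical $Z_G(S)$ variety.
\item The group $Z_G(T_H)$ is a torus.
\item If the generic $B$ stabilizer is connected, then $H$ and all $B$ stabilizers are connected.
\end{enumerate}
\end{lemma}

\begin{proof}
1. Suppose that $S$ fixes $y$ and $by$. The tori $S$ and $b^{-1}Sb$ lie in $B_y$ and have the same projection to $T$. They are therefore conjugate under the unipotent radical of $B_y$, so $by\in Z_B(S)y$.

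2. The variety $X^{T_H}$ contains $Z_G(T_H)/T_H$. By part 1, a Borel subgroup of $Z_G(T_H)$ has finitely many orbits on this group, so the group is a torus.

3. The finite cover $G\times^{H^\circ}N\to X$ is irreducible. It is trivial over $X^\circ$, since the stabilizer there is connected. So $H=H^\circ$.

The stabilizer of a $B$ orbit is connected if and only if the weight lattice of the orbit is saturated in $X^*(T)$. The weight lattice of a $G$ orbit is the intersection of that of $X$ with a subspace \cite{Kn1}. So the open $B$ orbit of each $G$ orbit has connected stabilizer.

Any other orbit $Y$ is not open in $P_sY$ for some $s$. By descending induction on dimension, the open orbit of $P_sY$ has connected stabilizer. This excludes case (N). In case (U), the stabilizer of $Y$ contains that of the open orbit with quotient $\mathbb A^1$. In case (T) the quotient is $\mathbb G_m$. In both cases it is connected.
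\end{proof}

\subsection{Soergel bimodules}\label{soergel}

We identify the center $Z$ of $U$ with $\C[\ft]^W$ by the Harish-Chandra isomorphism. For $\nu\in X_*(T)$, let $R_\nu$ be the completion of $H^\bullet_{P_\nu}(pt)$. Translation by $\nu$ identifies it with the completion of $Z$ at $\nu$.

For a semisimple complex $\theta\in D^b_{P_{\nu'}}(G/P_\nu)$, let $\HH(\theta)$ be its completed equivariant cohomology. It is an $(R_{\nu'},R_\nu)$ bimodule, and we call such bimodules \emph{Soergel bimodules}. We use the following facts \cite{So3,Wi}:
\begin{itemize}
\item $\HH(\theta)$ is free of finite rank on either side;
\item $\HH$ takes convolution to tensor product;
\item $\HH$ identifies $\hExt(\theta,\theta')$ with the space of bimodule maps.
\end{itemize}
In particular, direct summands of Soergel bimodules are Soergel bimodules.

Convolution with $\theta$ has a right adjoint, which is convolution with a semisimple complex $\theta^\vee$. Since $\HH$ is monoidal, $\HH(\theta^\vee)$ is the dual bimodule $\HH(\theta)^\vee=\Hom_{R_\nu}(\HH(\theta),R_\nu)$.

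\subsection{The quantized dual}\label{dual}

Put $O=\C[[z]]$ and $K=\C((z))$. Sheaves on the affine Grassmannian $\Gr_G$ are equivariant for $G(O)\rtimes\mathbb G_m$, where $\mathbb G_m$ rotates the loop. The equivariant cohomology of a point is $R_G=\C[\ft]^W[\hbar]$.

Let $\Sat$ be the category of semisimple complexes on $\Gr_G$, with morphisms $\Ext^\bullet$. It is monoidal under convolution and has duals $\cS^\vee$. Let $\cS_V$ be the object attached to a representation $V$ of $G^\vee$. The equivariant cohomology $\HH(\cS)$ is an $R_G$ bimodule. Let $U_\hbar$ be the Rees algebra of $U$.

\begin{theorem}[\cite{BF}]\label{BF}
\begin{enumerate}
\item The assignment $\cS_V\mapsto U_\hbar\otimes V$ extends to a fully faithful monoidal functor from $\Sat$ to $G^\vee$ equivariant $U_\hbar$ bimodules. On the unit object it is the Harish-Chandra isomorphism.
\item The functor $\HH$ is monoidal and fully faithful on $\Sat$. The bimodule $\HH(\cS)$ is free of finite rank on either side. It is supported on the images of finitely many graphs $x\mapsto x+\hbar\eta$ with $\eta\in X_*(T)$.
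\end{enumerate}
\end{theorem}

Let $X=G\times^HN$ with $H$ connected, and let $i:\Gr_H\to\Gr_G$ be the embedding. Following \cite{BFN1}, put
$$\mathcal T=\{(h,n)\in\Gr_H\times N(K)\mid n\in hN(O)\},\qquad \mathcal R=\{(h,n)\in\mathcal T\mid n\in N(O)\}.$$
The direct image $\mathcal A_N$ on $\Gr_H$ of the renormalized dualizing complex of $\mathcal R$ is a ring object \cite{BFN2}. We let loop rotation act on the variable $z$ only. The convention of \cite{BFN1} also scales $N$, which shifts the quantization parameter.

For $\cS\in\Sat$ define
$$\Phi(\cS)=H^\bullet_{H(O)\rtimes\mathbb G_m}(\Gr_H,\,i^!\cS\otimes^!\mathcal A_N).$$
This is an $R_H$ bimodule, finitely generated on the left. There are associative products $\Phi(\cS)\otimes\Phi(\cS')\to\Phi(\cS*\cS')$, induced by the product of $\mathcal A_N$ and by the map $i^!\cS*i^!\cS'\to i^!(\cS*\cS')$.

\begin{defn}[\cite{BFN2,Na}]
Put $A_\hbar=\bigoplus_V\Phi(\cS_V)\otimes V^*$, where $V$ runs over the irreducible representations of $G^\vee$. The $S$-dual of $T^*X$ is the spectrum of $A_\hbar/\hbar$, and its quantization is $A=A_\hbar/(\hbar-1)$.
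\end{defn}

By Theorem \ref{BF}, $A_\hbar$ is an algebra in the category of equivariant $U_\hbar$ bimodules. This gives the quantum moment map.

Let $\cC$ be the category with the objects of $\Sat$ and with morphisms
$$\Hom_\cC(\cS,\cS')=\Phi(\cS'*\cS^\vee)/(\hbar-1).$$
Composition is the product followed by the evaluation $\cS'^\vee*\cS'\to\mathbf 1$. By the definition of $A$, this is the category of free equivariant $A$ modules $A\otimes V$. We order the product of $A$ so that these are left modules. The other order only replaces $E$ by its opposite, which is isomorphic to $E$ by Verdier duality.

The right action of $Z$ on the objects of $\Sat$ makes $\cC$ a $Z$ linear category. It corresponds to the right action of $Z$ on the bimodules $A\otimes_U(U\otimes V)$.

\subsection{Localization}\label{loc}

Let a connected reductive group $\Gamma$ act on a variety $Y$, and let $a$ be a cocharacter with centralizer $\Gamma_a$. Direct image from the fixed locus identifies the completions at $a$ of $H^{BM,\Gamma_a}_\bullet(Y^a)$ and $H^{BM,\Gamma}_\bullet(Y)$. The Euler class of an equivariant vector bundle on $Y^a$ without $a$ invariants is invertible after this completion.

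\section{Attracting sets and Borel orbits}\label{s3}

In this section we prove Theorem \ref{generation}. Until its last paragraph, $X$ is any smooth affine spherical variety.

Let $\cF(X)$ be the space of $B$ invariant functions on $X$. Convolution with respect to the Euler characteristic makes it a representation of $W$. The element $w$ acts by direct image along $BwB\times^BX\to X$.

The four cases of Section \ref{s2} give the action of a simple reflection. In case (G) it fixes $1_Y$, and in case (U) it exchanges the two characteristic functions. In cases (T) and (N),
$$s1_{Y_o}=-1_{Y_o},\qquad s1_{Y_\pm}=1_{Y_\mp}+1_{Y_o},\qquad s1_{Y_c}=1_{Y_c}+2\cdot1_{Y_o}.$$
This is the module studied in \cite{KS}. It follows that
\begin{equation}\label{tri}
w1_Y\in\pm1_{wY}+\mathrm{span}\{1_{Y'}\mid d(Y')<d(Y)\}.
\end{equation}

Let $\beta\in X_*(T)$ and let $F$ be a component of $X^\beta$. Its attracting set $F^+$ is closed in $X$ and stable under $P_\beta$. Let $\pi:F^+\to F$ be the limit map. We form $\cF(F)$ using the Borel subgroup $B\cap L_\beta$ of $L_\beta$. For $f\in\cF(F)$, let $\Ind_\beta f$ be the direct image of $\pi^*f$ along
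$$B\times^{B\cap P_\beta}F^+\to X.$$
If $\beta$ is dominant, this is just $\pi^*f$ extended by zero.

\begin{defn}
Let $\cF_0(X)$ be the subrepresentation of $\cF(X)$ generated by the functions $1_{F^+}$, where $F$ is a component of $X^\nu$ and $\nu$ is dominant. We allow $\nu=0$, so $1_X\in\cF_0(X)$.
\end{defn}

\begin{lemma}\label{trans}
We have $\Ind_\beta\cF_0(F)\subset\cF_0(X)$.
\end{lemma}

\begin{proof}
Suppose first that $\beta$ is dominant. The map $\Ind_\beta$ commutes with the Weyl group of $L_\beta$, because $\pi$ is $P_\beta$ equivariant. Let $\nu$ be dominant for $L_\beta$ and let $F'$ be a component of $F^\nu$. For large $m$ the cocharacter $m\beta+\nu$ is dominant. The attracting set of $F'$ for this cocharacter is the preimage under $\pi$ of its attracting set for $\nu$ in $F$. This proves the claim for dominant $\beta$.

In general write $\beta=w\nu$, with $\nu$ dominant and $w$ of minimal length. Then $B\cap P_\beta=B\cap wBw^{-1}$ and $w^{-1}(B\cap L_\beta)w=B\cap L_\nu$. Hence $\Ind_\beta f=w\Ind_\nu(f')$, where $f'$ is the translate of $f$ to $w^{-1}F$.
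\end{proof}

\begin{prop}\label{functions}
We have $\cF_0(X)=\cF(X)$.
\end{prop}

\begin{proof}
We use induction on $\dim G+\dim X$. Call $\beta$ \emph{proper} unless it is central and acts trivially on $X$. For proper $\beta$, the induction hypothesis and Lemmas \ref{basic} and \ref{trans} give
\begin{equation}\label{ind}
\Ind_\beta\cF(F)\subset\cF_0(X).
\end{equation}

\emph{Step 1: the open orbit.} Choose a nonzero $B$ eigenvector $f$, of weight $\chi$, in the ideal of $X\setminus X^\circ$. Its nonvanishing locus is $X^\circ$. Let $P$ be the stabilizer of the line $\C f$. Linearize the action of $G$ on $X\times G/P$ by the ample line bundle attached to $\chi$.

Every eigenfunction of weight $m\chi$ is a multiple of $f^m$. So the semistable locus meets $X\times\{eP\}$ in $X^\circ$. The variety $X\times G/P$ is projective over an affine variety, and its unstable locus has the Kirwan--Ness stratification \cite{Ki}, \cite[\S2.1]{HL}. Each stratum has the form $G\times^{P_\beta}S$, where $S$ is the attracting set of an open $L_\beta$ stable subset of a component of the fixed locus of $\beta$.

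After conjugation we may assume that $\beta\in X_*(T)$ and that this component is $F\times L_\beta P/P$. The cocharacter $\beta$ acts nontrivially on the line bundle over the component, so $\langle\chi,\beta\rangle\ne0$. A central cocharacter that acts trivially on $X$ fixes $f$. Hence $\beta$ is proper.

The attracting set of $L_\beta P/P$ is $P_\beta P/P$. The stratum therefore meets $X\times\{eP\}$ in a subvariety isomorphic to
$$P\times^{P\cap P_\beta}\pi^{-1}(F^{ss}),$$
where $F^{ss}\subset F$ is open and stable under $P\cap L_\beta$. The space $P/(P\cap P_\beta)\subset G/P_\beta$ is a union of Schubert cells, indexed by certain elements $u$ of the Weyl group of $P$. So the characteristic function of this subvariety is $\sum_u\Ind_{u\beta}(1_{uF^{ss}})$.

By (\ref{ind}) we get $1_X-1_{X^\circ}\in\cF_0(X)$. Hence $1_{X^\circ}\in\cF_0(X)$.

\emph{Step 2: the other orbits.} We show that $1_Y\in\cF_0(X)$ by induction on $d(Y)$. If $d(Y)$ is minimal, then $Y=wX^\circ$ for some $w$, and (\ref{tri}) gives $1_Y=\pm w1_{X^\circ}$.

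Otherwise choose a generic cocharacter $\beta$ of $A_Y$, so that $X^\beta=X^{A_Y}$. We can take it to be proper, since the cocharacters that are not proper lie in $A_{X^\circ}$, which has smaller dimension. By (\ref{tri}) we may replace $Y$ by a translate and assume that $\beta$ is dominant. Then $\Ind_\beta(1_{Y^\beta})$ is the characteristic function of $\pi^{-1}(Y^\beta)$, and it lies in $\cF_0(X)$.

The set $\pi^{-1}(Y^\beta)$ contains $Y$. Let $Y'$ be any orbit in it, and let $y'\in Y'$ be fixed by $A_{Y'}$. Then $A_{Y'}$ fixes $\pi(y')\in Y$, so $A_{Y'}\subset A_Y$. If equality holds, then $\beta$ fixes $y'$, and $y'=\pi(y')\in Y$. Thus all the orbits other than $Y$ have smaller $d$, and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{generation}]
By Lemma \ref{basic} all $B$ stabilizers are connected. So the stalkwise Euler characteristic identifies the complexified Grothendieck group of $D^b_B(X)$ with $\cF(X)$, and the $\IC_Y$ form a basis.

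Consider the span of the induced sheaves. Convolution with the constant sheaf on $P_s/B$ preserves sums of shifts of induced sheaves, and acts on $\cF(X)$ by $1+s$. So the span is $W$ stable. It contains each $1_{F^+}$, as we see by taking for $\theta$ the sheaf of the closed orbit. By Proposition \ref{functions} it is all of $\cF(X)$.
\end{proof}

\section{Ext groups of induced sheaves}\label{s4}

In this section we embed the Ext groups between induced sheaves into spaces of module maps. Until the end of Section \ref{s6}, $X=G\times^HN$ is as in Theorem \ref{general}, and $T_H\subset T$ is a maximal torus of $H$.

We identify $D^b_{P_\nu}(X)$ with $D^b_H(G/P_\nu\times N)$. Complexes on $P_{\nu'}\backslash G/P_\nu$ act by convolution on the right.

For $\nu\in X_*(T_H)$ put $Q_\nu=P_\nu\cap H$, and let $R^H_\nu$ be the completion of $H^\bullet_{Q_\nu}(pt)$. Let $\delta_\nu$ be the dualizing complex of the smooth closed subvariety
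$$C_\nu=H\times^{Q_\nu}N^{\nu+}\subset G/P_\nu\times N.$$
As a subvariety of $X$, this is the component of $X^{\nu+}$ through the base point. For a cocharacter $\mu$ of $G$, the components of $X^{\mu+}$ correspond to the $H$ conjugacy classes of those $\nu$ that are $G$ conjugate to $\mu$. So the induced sheaves are the simple summands of the complexes $\delta_\nu*\theta$.

Let $\nu,\nu'\in X_*(T_H)$. Every semisimple $\theta\in D^b_{P_{\nu'}}(G/P_\nu)$ is a summand of a sum of shifts of complexes $p_*\omega_Y$, where $Y$ is a smooth projective $P_{\nu'}$ variety and $p:Y\to G/P_\nu$ is equivariant. For $\theta=p_*\omega_Y$, the complex $\delta_{\nu'}*\theta$ is the direct image of the dualizing complex under the proper map
\begin{equation}\label{res}
H\times^{Q_{\nu'}}(Y\times N^{\nu'+})\to G/P_\nu\times N.
\end{equation}
The source is smooth, so the direct image is semisimple.

\begin{prop}\label{pure}
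The group $\Ext^\bullet(\delta_\nu,\delta_{\nu'}*\theta)$ is pure, and it is free over $H^\bullet_H(pt)$.
\end{prop}

\begin{proof}
Put $\mathcal G=\delta_{\nu'}*\theta$. Up to a shift, the group is the $Q_\nu$ equivariant cohomology of the $!$ restriction of $\mathcal G$ to $\{eP_\nu\}\times N^{\nu+}$.

Let $\mathbb G_m$ act through $2\nu$ combined with the scaling of $N$. The point $(eP_\nu,0)$ is an isolated fixed point, and its attracting set is $\{eP_\nu\}\times N^{\nu+}$. The complex $\mathcal G$ is pure, and it is equivariant for this action by (\ref{res}). The nonequivariant cohomology of the $!$ restriction is thus a hyperbolic localization of $\mathcal G$, and it is pure by Braden's theorem \cite{Br}.

The group $Q_\nu$ is connected. By purity, the spectral sequence for its equivariant cohomology degenerates. So the equivariant cohomology is pure and free over $H^\bullet_{Q_\nu}(pt)$, and hence over $H^\bullet_H(pt)$.
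\end{proof}

Let $0:G/P_\nu\to G/P_\nu\times N$ be the zero section. For $\mathcal G\in D^b_H(G/P_\nu\times N)$, let $\MM_f(\mathcal G)$ be the completion of $H^\bullet_H(G/P_\nu,0^!\mathcal G)$. It is a right $R_\nu$ module. The functor $0^!$ commutes with convolution, and $\HH(\theta)$ is free. So there are natural isomorphisms
$$\MM_f(\delta_\nu)=R^H_\nu,\qquad \MM_f(\mathcal G*\theta)=\MM_f(\mathcal G)\otimes\HH(\theta).$$
In particular $\MM_f$ gives a map
\begin{equation}\label{jf}
\hExt(\delta_\nu,\delta_{\nu'}*\theta)\to\Hom_{R_\nu}\big(R^H_\nu,\;R^H_{\nu'}\otimes_{R_{\nu'}}\HH(\theta)\big).
\end{equation}

We describe it for $\theta=p_*\omega_Y$. Let $k:Y_H\to Y$ be the preimage of the closed subvariety $H/Q_\nu\subset G/P_\nu$. Let $\mathcal T_Y$ be the vector bundle on $Y_H$ whose fibre over $hQ_\nu$ is $hN^{\nu+}$. Let $\mathcal R_Y\subset\mathcal T_Y$ be the subvariety of vectors that lie in $N^{\nu'+}$.

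The fibre product of (\ref{res}) with $C_\nu$ is $H\times^{Q_{\nu'}}\mathcal R_Y$. So the source of (\ref{jf}) is the completion of $H^{BM,Q_{\nu'}}_\bullet(\mathcal R_Y)$. Applying $0^!$ to a class $c$ amounts to taking its Gysin restriction to the zero section of $C_\nu$. Hence $c$ is sent to the map
\begin{equation}\label{formula}
f\mapsto k_*(f\cap0^*c).
\end{equation}
Here $0^*$ is the direct image from $\mathcal R_Y$ to $\mathcal T_Y$ followed by the inverse of the Thom isomorphism, and $f$ is pulled back from $H/Q_\nu$.

\begin{lemma}\label{inj}
The map (\ref{jf}) is injective.
\end{lemma}

\begin{proof}
We may take $\theta=p_*\omega_Y$. By Proposition \ref{pure}, it is enough to show that the kernel of $k_*0^*$ is torsion over $H^\bullet_H(pt)$. We apply the localization theorem for $T_H$.

The varieties $\mathcal R_Y$ and $\mathcal T_Y$ have the same $T_H$ fixed points. So $0^*$ becomes an isomorphism. Since $Z_G(T_H)$ is a torus, $T_H$ has isolated fixed points on $G/P_\nu$. The fixed locus of $Y_H$ is therefore open and closed in that of $Y$, and $k_*$ becomes injective.
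\end{proof}

\begin{defn}
For a Soergel bimodule $\cB\cong\HH(\theta)$, let
$$\Phi^f_{\nu',\nu}(\cB)\subset\Hom_{R_\nu}(R^H_\nu,R^H_{\nu'}\otimes_{R_{\nu'}}\cB)$$
be the image of (\ref{jf}).
\end{defn}

Since $\HH$ is fully faithful, this subspace depends only on $\cB$, and it is functorial for all bimodule maps.

Fix a dominant regular $\lambda\in X_*(T)$, so that $P_\lambda=B$. Let $\theta$ and $\theta'$ be semisimple complexes on $P_\nu\backslash G/B$ and $P_{\nu'}\backslash G/B$. Put $\cB=\HH(\theta)$ and $\cB'=\HH(\theta')$. An $R_\lambda$ linear map $R^H_\nu\otimes\cB\to R^H_{\nu'}\otimes\cB'$ corresponds by adjunction to an $R_\nu$ linear map $R^H_\nu\to R^H_{\nu'}\otimes\cB'\otimes\cB^\vee$, which we call its \emph{mate}.

\begin{cor}\label{mate}
The functor $\MM_f$ identifies $\hExt(\delta_\nu*\theta,\delta_{\nu'}*\theta')$ with the space of maps $R^H_\nu\otimes\cB\to R^H_{\nu'}\otimes\cB'$ whose mate lies in $\Phi^f_{\nu',\nu}(\cB'\otimes\cB^\vee)$.
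\end{cor}

\begin{proof}
By adjunction the group equals $\hExt(\delta_\nu,\delta_{\nu'}*\theta'*\theta^\vee)$. The functor $\MM_f$ takes this adjunction to the one for modules. Now apply Lemma \ref{inj}.
\end{proof}

\section{Fixed points of loop rotation}\label{s5}

In this section we give the same description for the morphisms in $\cC$, after completing at $\lambda$.

\subsection{A representation of $\cC$}

For $\cS\in\Sat$ put
$$\MM(\cS)=H^\bullet_{H(O)\rtimes\mathbb G_m}(\Gr_G,\cS)=R_H\otimes_{R_G}\HH(\cS).$$
Direct image from $\mathcal R$ to $\mathcal T$, followed by the inverse of the Thom isomorphism, gives a morphism $0^*:\mathcal A_N\to\omega_{\Gr_H}$. Together with $i_*i^!\cS\to\cS$, it defines a map $\mathrm{can}:\Phi(\cS)\to\MM(\cS)$. Put
$$j:\Phi(\cS)\to\Hom_{R_G}(R_H,\MM(\cS)),\qquad j(\varphi)(f)=\mathrm{can}(\varphi f).$$

\begin{lemma}\label{mult}
For $\varphi\in\Phi(\cS)$ and $\varphi'\in\Phi(\cS')$ we have $j(\varphi\varphi')=(j(\varphi)\otimes1)\circ j(\varphi')$.
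\end{lemma}

\begin{proof}
First, $0^*$ is a morphism of ring objects. This is the argument of \cite[Lemma 5.11]{BFN1}, which takes place on the level of sheaves, as follows. The product of $\mathcal A_N$ is a refined pullback to the space of triples $(h_1,h_2,n)$ with
$$n\in N(O)\cap h_1N(O)\cap h_1h_2N(O),$$
followed by a proper direct image. Pushing the first factor $c_1$ from $\mathcal R$ to $\mathcal T$ drops the condition $n\in N(O)$, and turns $c_1$ into the pullback of $0^*c_1$. By base change, the refined pullback becomes the twisted product of $0^*c_1$ with the second factor $c_2$. Pushing $c_2$ to $\mathcal T$ then gives the twisted product of $0^*c_1$ and $0^*c_2$.

We may therefore assume that $N=0$. The class $\mathrm{can}(\varphi\varphi')$ is the direct image of the twisted product of $\varphi$ and $\varphi'$ along
$$\Gr_H\tilde\times\Gr_H\subset\Gr_H\tilde\times\Gr_G\subset\Gr_G\tilde\times\Gr_G.$$
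The first inclusion gives $\varphi\otimes\mathrm{can}(\varphi')\in\Phi(\cS)\otimes_{R_H}\MM(\cS')$. The second takes this to $(j(\varphi)\otimes1)(\mathrm{can}\,\varphi')$. It remains to replace $\varphi'$ by $\varphi'f$.
\end{proof}

From now on we set $\hbar=1$. Let $\varphi\in\Phi(\cS'*\cS^\vee)$ act by the map $\MM(\cS)\to\MM(\cS')$ whose mate is $j(\varphi)$. By Lemma \ref{mult}, this makes $\MM$ a functor from $\cC$ to right $Z$ modules.

\subsection{Localization of $\Phi$}

We denote by a subscript $\nu',\nu$ the completion of a bimodule at $\nu'$ on the left and at $\nu$ on the right.

Consider the cocharacter $a=(\nu',1)$ of $G\times\mathbb G_m$. We choose signs so that it acts on loops by $x(z)\mapsto\nu'(t)^{-1}x(tz)$. Its centralizer in $G(O)$ is $z^{\nu'}P_{\nu'}z^{-\nu'}$, which we identify with $P_{\nu'}$. Its fixed locus on the Grassmannian is
$$\Gr_G^a=\bigsqcup_{\nu\in X_*(T)/W}z^{\nu'}Gz^{-\nu}G(O)/G(O)\cong\bigsqcup_\nu G/P_\nu.$$
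On the component $G/P_\nu$, the right action of $R_G$ is given by the tautological $P_\nu$ bundle, translated by $\nu$. In particular, after completing at $\nu'$ on the left, it is supported at $\nu$.

Every object of $\Sat$ is a summand of a sum of shifts of complexes $p_*\omega_{\mathbf Y}$, where $p:\mathbf Y\to\Gr_G$ is an equivariant resolution of a Schubert variety. Let $Y$ be the part of $\mathbf Y^a$ that lies over $G/P_\nu$. It is a smooth projective $P_{\nu'}$ variety. Put $\theta=p_*\omega_Y$. By Subsection \ref{loc}, direct image from the fixed locus gives
\begin{equation}\label{locH}
\HH(\theta)\xrightarrow{\sim}\HH(p_*\omega_{\mathbf Y})_{\nu',\nu}.
\end{equation}

\begin{lemma}\label{occur}
For $\cS\in\Sat$, the bimodule $\HH(\cS)_{\nu',\nu}$ is a Soergel bimodule. Every indecomposable Soergel bimodule is a summand of one of these.
\end{lemma}

\begin{proof}
The first claim follows from (\ref{locH}).

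Let $\Omega$ be a $P_{\nu'}$ orbit in $G/P_\nu$, and let $\Gr^\eta$ be the $G(O)$ orbit that contains it. The orbits of the centralizer of $a$ are open in $(\Gr^\eta)^a$. So $\Omega$ is open in the fixed locus of the closure of $\Gr^\eta$. Choose a resolution $\mathbf Y$ of this closure that is an isomorphism over $\Gr^\eta$. Then a shift of $\IC_\Omega$ is a summand of $\theta$.
\end{proof}

\begin{prop}\label{key}
Let $\cS\in\Sat$ and $\nu,\nu'\in X_*(T_H)$. The map $j$ induces an isomorphism
$$\Phi(\cS)_{\nu',\nu}\xrightarrow{\sim}\Phi^f_{\nu',\nu}\big(\HH(\cS)_{\nu',\nu}\big).$$
\end{prop}

\begin{proof}
Both sides are functorial in $\cS$, so we may take $\cS=p_*\omega_{\mathbf Y}$. Let $\mathbf k:\mathbf Y_H\to\mathbf Y$ be the preimage of $\Gr_H$. For large $d$, let $\mathbf T$ be the vector bundle on $\mathbf Y_H$ with fibre $hN(O)/z^dN(O)$. Let $\mathbf R\subset\mathbf T$ be the subvariety of vectors that lie in $N(O)/z^dN(O)$. By base change, $\Phi(\cS)$ is the equivariant Borel--Moore homology of $\mathbf R$, and
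$$j(c)(f)=\mathbf k_*(f\cap0^*c).$$

We take the fixed points of $a=(\nu',1)$. The components of $\Gr_H^a$ are the varieties $H/Q_\nu$, for $\nu$ in $X_*(T_H)$ up to $H$ conjugacy. The completion at $\nu$ on the right selects the component $H/Q_\nu$. The part of $\mathbf Y_H^a$ over it is $Y_H$.

Multiplication by $z^{\nu'}$ identifies $N$ with $N(K)^a$, and $N^{\nu'+}$ with $N(O)^a$. For $h=z^{\nu'}h_0z^{-\nu}$ with $h_0\in H$, it identifies $h_0N^{\nu+}$ with $(hN(O))^a$. So the fixed loci of $\mathbf T$ and $\mathbf R$ over $Y_H$ are the varieties $\mathcal T_Y$ and $\mathcal R_Y$ of Section \ref{s4}.

Let $\iota$ denote the inclusions of fixed loci. By Subsection \ref{loc}, $\iota_*$ is an isomorphism from the completion of $H^{BM,Q_{\nu'}}_\bullet(\mathcal R_Y)$ onto $\Phi(\cS)_{\nu',\nu}$. It commutes with direct images and with the cap product by $f$. By the excess intersection formula,
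$$0^*\iota_*c=\iota_*(e\cap0^*c),$$
where $e$ is the Euler class of the moving part of $\mathbf T|_{Y_H}$.

Under (\ref{locH}), the map $j(\iota_*c)$ is therefore the map (\ref{formula}) attached to $e\cap c$. The class $e$ is invertible after completion, so $c\mapsto e\cap c$ is bijective. The proposition now follows from Lemma \ref{inj}.
\end{proof}

\subsection{The comparison}

Let $\widehat\cC$ be obtained from $\cC$ by tensoring the morphisms over $Z$ with $R_\lambda$. Let $\widehat{\mathcal I}$ be the category of sums of shifts of induced sheaves, with morphisms $\hExt_B$.

\begin{theorem}\label{comparison}
There is a fully faithful $R_\lambda$ linear functor $\Psi:\widehat\cC\to\widehat{\mathcal I}$. Every induced sheaf is a summand of an object in its image.
\end{theorem}

\begin{proof}
By the support property in Theorem \ref{BF}, the module $\HH(\cS)\otimes_ZR_\lambda$ is a finite sum of the bimodules $\HH(\cS)_{\mu,\lambda}$, with $\mu\in X_*(T)/W$. We have $X_*(T)\cap\mathrm{Lie}(T_H)=X_*(T_H)$. So the points of $\mathrm{Spec}\,R_H$ over such $\mu$ are conjugacy classes of cocharacters $\nu$ of $H$. Hence
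$$\MM(\cS)\otimes_ZR_\lambda=\bigoplus_\nu R^H_\nu\otimes_{R_\nu}\cB_\nu,\qquad \cB_\nu=\HH(\cS)_{\nu,\lambda},$$
where $\nu$ runs over representatives of these classes.

By Lemma \ref{occur} we can choose isomorphisms $\cB_\nu\cong\HH(\theta_\nu)$. Define
$$\Psi(\cS)=\bigoplus_\nu\delta_\nu*\theta_\nu.$$
Then $\MM_f(\Psi(\cS))=\MM(\cS)\otimes_ZR_\lambda$. By the same lemma, every induced sheaf occurs in some $\Psi(\cS)$.

The space $\Hom_\cC(\cS,\cS')=\Phi(\cS'*\cS^\vee)$ carries three commuting actions: of $R_H$ on the left, of $Z$ in the middle, and of $R_H$ on the right. It is finite over the first. The functor $\HH$ is faithful, so the support property also holds for the action of $Z\otimes Z$ on the objects of $\Sat$. It follows that
$$\Hom_{\widehat\cC}(\cS,\cS')=\bigoplus_{\nu',\nu}e_\lambda\,\Phi(\cS'*\cS^\vee)_{\nu',\nu},$$
where $e_\lambda$ is the projection onto the summand on which the middle action is supported at $\lambda$.

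The corresponding summand of $\HH(\cS'*\cS^\vee)_{\nu',\nu}$ is $\cB'_{\nu'}\otimes_{R_\lambda}\cB_\nu^\vee$. By Proposition \ref{key} and the functoriality of $\Phi^f$, the map $j$ is an isomorphism
$$\Hom_{\widehat\cC}(\cS,\cS')\xrightarrow{\sim}\bigoplus_{\nu',\nu}\Phi^f_{\nu',\nu}(\cB'_{\nu'}\otimes\cB_\nu^\vee).$$
By Corollary \ref{mate}, the functors $\MM$ and $\MM_f$ thus embed $\Hom_{\widehat\cC}(\cS,\cS')$ and $\hExt_B(\Psi\cS,\Psi\cS')$ onto the same space of module maps. This defines $\Psi$ on morphisms. It respects composition, because $\MM$ and $\MM_f$ do.
\end{proof}

\begin{Remark}
Soergel bimodules over $(R_\lambda,R_\lambda)$ act on sheaves by convolution. They act on the idempotent completion of $\widehat\cC$ as summands of objects of $\Sat$. The faithful functors $\MM_f$ and $\MM$ take both actions to the tensor product. So $\Psi$ is compatible with the action of the finite Hecke category.
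\end{Remark}

\section{Monodromic modules}\label{s6}

In this section we pass from $\widehat\cC$ to $\cO$.

Let $HC$ be the category of $U$ bimodules whose adjoint action integrates to $G^\vee$. Let $HC_\lambda$ be the subcategory on which the right action of the maximal ideal of $\lambda$ in $Z$ is locally nilpotent. Let $M_n$ be the thickened Verma module, induced from $\C[\ft]/\fm^n$ with generalized highest weight $\lambda-\rho$.

\begin{theorem}[\cite{BG,So1}]\label{BG}
The functor that sends a finitely generated $\cB\in HC_\lambda$ to $\cB\otimes_UM_n$, for large $n$, extends by direct limits to an equivalence between $HC_\lambda$ and the category of monodromic $U$ modules.
\end{theorem}

This functor commutes with tensoring on the left by objects of $HC$. It takes the right action of $R_\lambda$ to the action of $\C[\ft]$ by monodromy.

\begin{proof}[Proof of Theorem \ref{general}]
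The algebra $A$ is an algebra object of $HC$. By Theorem \ref{BG}, monodromic $A$ modules are equivalent to $A$ module objects of $HC_\lambda$.

An $A$ module object of $HC$ is the same as a $G^\vee$ equivariant $A$ module. The modules $A\otimes V$ are compact projective generators of this category. It is therefore the category of contravariant linear functors from $\cC$ to vector spaces. The objects that lie in $HC_\lambda$ are the functors on which the maximal ideal of $\lambda$ is locally nilpotent, and these extend uniquely to $\widehat\cC$.

By Theorem \ref{comparison}, $\widehat\cC$ is Morita equivalent to the algebra $\widehat E^{ind}$. So monodromic $A$ modules are equivalent to $\widehat E^{ind}$ modules on which $\fm$ is locally nilpotent.

The algebra $E^{ind}$ is finite over $H^\bullet_H(pt)$, hence over $H^\bullet_G(pt)$, and hence over $\C[\ft]$. A monodromic $A$ module is finitely generated if and only if the corresponding bimodule is a quotient of some $(A\otimes V)/\fm^n$. This holds if and only if the $\widehat E^{ind}$ module is finite dimensional. Passing to inverse limits gives the statement for $\widehat\cO$.

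Finally, $E^{ind}$ is nonnegatively graded, and its degree zero part is a product of copies of $\C$ indexed by the induced sheaves. This describes the simple and the indecomposable projective modules.
\end{proof}

\begin{proof}[Proof of part 1 of Theorem \ref{main}]
By Lemma \ref{basic}, Theorem \ref{general} applies to $X$. By Theorem \ref{generation}, $E^{ind}=E$.
\end{proof}

By Theorem \ref{BG}, the projective covers of the simple monodromic $U$ modules correspond to the indecomposable summands of the bimodules $(U\otimes V)\otimes_ZR_\lambda$. By Theorem \ref{BF} and Lemma \ref{occur}, these correspond to the indecomposable Soergel bimodules $\HH(\theta)$ over $(R_\nu,R_\lambda)$, with $\nu$ dominant. This defines the indexing $L(\nu,\theta)$. Let $P(\nu,\theta)$ be the projective cover of $L(\nu,\theta)$.

\begin{proof}[Proof of Corollary \ref{char}]
The multiplicity in question is
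$$\dim\Hom_U(P(\nu,\theta),L_Y)=\dim\Hom_A(A\otimes_UP(\nu,\theta),L_Y).$$
This is the multiplicity of $P_Y$ in the projective object $A\otimes_UP(\nu,\theta)$. By its construction, $\Psi$ takes this object to $\bigoplus\delta_{\nu_1}*\theta$, where $\nu_1$ runs over the conjugacy classes of cocharacters of $H$ that are $G$ conjugate to $\nu$. Up to shifts of its summands, this is $\C_{X^{\nu+}}*\theta$.
\end{proof}

\section{Koszul duality}\label{s7}

In this section $X$ is as in Theorem \ref{main}. We prove the last two parts of that theorem.

\begin{prop}\label{formal}
There is an equivalence $D^b_B(X)\cong\Perf(E)$ that sends $L$ to $E$.
\end{prop}

\begin{proof}
By Theorem \ref{generation}, some finite sum $L'$ of direct images of constant sheaves under maps of the form (\ref{res}) contains a shift of every $\IC_Y$. The $\IC_Y$ generate $D^b_B(X)$, so $L'$ does too.

By adjunction and Proposition \ref{pure}, the group $\Ext^k_B(L',L')$ is pure of weight $k$. Here, as usual, we spread out and use Frobenius weights. A dg endomorphism algebra with this property is formal \cite[Appendix B]{PV}. So $D^b_B(X)$ is the perfect derived category of $\Ext^\bullet_B(L',L')$. This algebra is graded Morita equivalent to $E$.
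\end{proof}

\begin{prop}\label{gldim}
The algebra $E$ has finite global dimension.
\end{prop}

\begin{proof}
Order the orbits $Y_1,\dots,Y_r$ so that each $Y_1\cup\dots\cup Y_k$ is closed. Let $\Delta_k$ and $\nabla_k$ be the $!$ and $*$ extensions of the constant sheaf on $Y_k$. We regard them as perfect dg $E$ modules.

The stabilizers are connected and solvable. So $\Ext^\bullet(\Delta_k,\Delta_k)=\Ext^\bullet(\nabla_k,\nabla_k)$ is a polynomial ring $S_k$. The group $\Ext^\bullet(\Delta_l,\nabla_k)$ equals $S_k$ for $l=k$ and vanishes otherwise.

Call a dg module $M$ \emph{finite} if $\Ext^\bullet(\Delta_k,M)$ is finitely generated over $S_k$ for all $k$. Perfect modules and finite dimensional modules are finite, and cones of maps between finite modules are finite. We claim that every finite module is perfect.

Suppose that $M$ is finite and that $\Ext^\bullet(\Delta_l,M)=0$ for $l<k$. The cone of $\Delta_k\to\nabla_k$ is built from the $\Delta_l$ with $l<k$. Hence $R\Hom(\nabla_k,M)=R\Hom(\Delta_k,M)$. Its cohomology is finitely generated over the polynomial ring $S_k$, so it is perfect over $R\Hom(\nabla_k,\nabla_k)$. The evaluation map
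$$R\Hom(\nabla_k,M)\otimes_{R\Hom(\nabla_k,\nabla_k)}\nabla_k\to M$$
therefore has perfect source. Its cone is finite and is right orthogonal to $\Delta_1,\dots,\Delta_k$. After $r$ such steps the cone is zero, which proves the claim.

In particular each simple graded module is perfect as a dg module. So the total Ext group between any two of them is finite dimensional. These groups count the generators in the minimal graded projective resolutions, which are therefore finite.
\end{proof}

\begin{proof}[Proof of parts 2 and 3 of Theorem \ref{main}]
Part 2 consists of Propositions \ref{formal} and \ref{gldim}.

The functor $\Ext^\bullet_B(L,-)$ identifies semisimple complexes with finitely generated graded projective $E$ modules. By Proposition \ref{gldim} it induces an equivalence
$$\widehat\kappa:D^{gr}_B(X)\xrightarrow{\sim}D^b(\widehat\cO^{gr}).$$
It sends $\IC_Y$ to the graded lift of $P_Y$.

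Totalization of a complex of graded projective modules, together with Proposition \ref{formal}, gives a functor $\mathrm{real}:D^{gr}_B(X)\to D^b_B(X)$ whose image generates. Let $\langle1\rangle$ be the grading shift combined with the opposite cohomological shift. Then
$$\Hom(\mathrm{real}\,\mathcal G,\mathrm{real}\,\mathcal G')=\bigoplus_n\Hom(\mathcal G,\mathcal G'\langle n\rangle).$$
So $D^{gr}_B(X)$ is a graded version of $D^b_B(X)$.

On the other side, completion and part 1 give exact functors $\widehat\cO^{gr}\to\widehat\cO$ and $\cO^{gr}\to\cO$. All simple objects and all projective objects have graded lifts. The Ext groups between images are the products of the graded Ext groups over all shifts. So these are graded versions as well.

Finally, an object $\mathcal G\in D^b_B(X)$ is compact in the unbounded equivariant category if and only if its equivariant costalk along every orbit is finite dimensional. This holds if and only if $\Ext^\bullet_B(L,\mathcal G)$ is finite dimensional. For $\mathcal G=\mathrm{real}\,\mathcal G'$, that group is the total cohomology of $\widehat\kappa(\mathcal G')$. Truncating the grading shows that the complexes with finite dimensional cohomology form the category $D^b(\cO^{gr})$. This gives the equivalence $\kappa$.
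\end{proof}

\end{document}
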